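# The inverse volume law and the spectral gap for the exact ground state of a Coulomb insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider tight-binding insulators on the torus $(\mathbb Z/L\mathbb Z)^3$ with the unscreened $1/r$ interaction. For any Coulomb strength, and hopping below a threshold independent of $L$, we prove that the ground state is unique and uniformly gapped. We also prove that its exact energy is $L^3e+c+o(1)$, where $c$ is an explicit functional of the macroscopic dielectric tensor. The main tool is a multiscale zero-freeness theorem, based on a maximum principle for complex weights.

## 1. Introduction

### 1.1 Previous results

Periodic electronic structure calculations replace a crystal by a torus of $L^3$ cells, equivalently a mesh of $N_k=L^3$ wave vectors. The energy per cell is then extrapolated, usually assuming an error proportional to $N_k^{-1}$; see [4].

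The existing proofs of such laws concern approximate theories.

- Xing, Li and Lin [3] treated Hartree–Fock theory and MP2.
- Xing and Lin [1] proved an $O(N_k^{-1/3})$ bound for a fixed number of coupled cluster doubles iterations. In [2] they obtained $O(N_k^{-1})$ with a consistent Madelung correction. Their results for converged amplitudes assume convergence and uniform control of the iteration.

For the exact energy, the thermodynamic limit of crystals is known to exist [5, 6], without a sharp rate. A leading correction was derived heuristically for the electron gas in [7, 8].

One obstacle is that insulators were not known to stay gapped under the Coulomb interaction. Stability theorems require short-range or summable interactions [9–12], and Lapa and Levin [12] pose the $1/r$ case as an open problem. Even after neutrality is used, the remaining dipolar interaction is not summable.

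### 1.2 The model

Each site $x$ of $\Lambda=(\mathbb Z/L\mathbb Z)^3$ carries finitely many fermionic orbitals, with particle number $n_x$. We fix the following data.

- An on-site Hamiltonian $h$ that conserves particle number. Its lowest eigenvalue is $0$ and is simple, with $n_0$ particles. All other eigenvalues are at least $\Delta>0$. The charge is $q_x=n_x-n_0$.
- A self-adjoint, number-conserving operator $T$ on the sites $\{0,\dots,R\}^3$, with $R\ge1$. It may contain arbitrary hopping and interaction terms.
- The potential $v(x)=1/|x|$ on $\mathbb Z^3\setminus\{0\}$, with $v(0)=U>8/3$. Its Fourier transform $\hat v$ is smooth and nonnegative away from $2\pi\mathbb Z^3$ (Section 2).

Write $h_x,T_x$ for translates, and $\hat q(k)=\sum_xe^{-\mathrm ik\cdot x}q_x$. For $L>R$ let

$$H_L=\sum_xh_x+t\sum_xT_x+\frac{\lambda}{2L^3}\sum_{k\ne0}\hat v(k)\,\hat q(k)\hat q(-k),$$

where $k\in\frac{2\pi}L\mathbb Z^3\cap(-\pi,\pi]^3$. This is the Ewald interaction. Each charge interacts with its own images, so the Madelung term is included.

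Let $E_L$ be the lowest eigenvalue of $H_L$. When the ground state is unique and neutral, let

$$S_L(k,\omega)=\sum_x\int_{\mathbb R}e^{\mathrm i\omega\sigma-\mathrm ik\cdot x}\,\langle q_x(\sigma)q_0(0)\rangle\,d\sigma ,$$

where the bracket is the time-ordered ground-state correlation in imaginary time.

Write $\hat n=n/|n|$. For $F\in C^\infty(S^2)$ define the quadrature error

$$\mathcal E[F]=\lim_{\alpha\downarrow0}\Big(\sum_{n\in\mathbb Z^3\setminus0}-\int_{\mathbb R^3}dn\Big)F(\hat n)\,\theta(\alpha n).\tag{1.1}$$

Here $\theta$ is any Schwartz function with $\theta(0)=1$. The limit exists and does not depend on $\theta$ (Section 6.3), and $\mathcal E[1]=-1$.

### 1.3 The result

**Theorem 1.** *Fix $\lambda_0>0$ and $0<\gamma<\Delta$. There are $t_0,C>0$ such that the following hold for all $0\le\lambda\le\lambda_0$, all real $|t|<t_0$ and all $L>R$.*

**(a) Gap.** *$H_L$ has a unique ground state in Fock space. It is neutral, and the gap above it is at least $\gamma$.*

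**(b) Inverse volume law.** *$E_L$ extends holomorphically to the disc $|t|<t_0$. There is a holomorphic function $e(t)$ such that, on this disc,*

$$|L^{-3}E_L-e|\le CL^{-3}.$$

**(c) Dielectric tensor.** *There are real symmetric $3\times3$ matrices $\varepsilon(\omega)\ge1$, with $\|\varepsilon(\omega)-1\|\le C/(1+\omega^2)$, such that for every $n\in\mathbb Z^3\setminus0$ and $\omega\in\mathbb R$,*

$$\lim_{L\to\infty}\big[1-\lambda\hat v(k)S_L(k,\omega)\big]_{k=2\pi n/L}=\frac1{\hat n\cdot\varepsilon(\omega)\hat n}.$$

**(d) The coefficient.**

$$\lim_{L\to\infty}(E_L-L^3e)=\frac1{4\pi}\int_{\mathbb R}\mathcal E\big[\log(\hat n\cdot\varepsilon(\omega)\hat n)\big]\,d\omega .\tag{1.2}$$

Here $\varepsilon(\omega)$ is the exact dielectric tensor at imaginary frequency $\mathrm i\omega$. If it is scalar, (1.2) equals $-\frac1{2\pi}\int_0^\infty\log\varepsilon(\omega)\,d\omega$. Formally substituting $\varepsilon=1+\omega_p^2/\omega^2$ gives the plasmon correction $-\omega_p/2$ of [7, 8].

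The rate in (b) is sharp. Let $\Omega$ be the ground state at $t=0$. We show in Section 6.4 that (1.2) equals

$$-\frac{2\pi}3\lambda t^2\sum_\alpha\frac{|\langle\alpha|\sum_xT_x|\Omega\rangle|^2\,|d_\alpha|^2}{E_\alpha^2}+O(t^3).\tag{1.3}$$

The sum runs over excited product eigenstates at $t=0$, modulo translations, with energies $E_\alpha$ and dipole moments $d_\alpha$. For $\lambda>0$ and small $t\ne0$, this is nonzero whenever $T$ creates a dipole.

To our knowledge, (a) is the first gap stability theorem for the unscreened Coulomb interaction in three dimensions, and (b)–(d) are the first sharp finite-size asymptotics for the exact energy of such a system. No truncation is made and no convergence is assumed. The Coulomb and on-site interactions need not be weak.

The theorem is limited to lattice models with small hopping. It does not cover general band structures or truncated coupled cluster theory, so it does not contain the results of [1–3].

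### 1.4 Method

We write the Coulomb interaction as an average over a Gaussian field, decomposed into scales by the Fefferman–de la Llave formula [15]. Expanding in $t$ as in [9] gives a gas of neutral charge histories with complex weights.

Classical dipole gases have been controlled by renormalization group expansions [13, 14]. We use a different argument (Section 3), which needs no counterterms or large-field regulators. It integrates one variable at a time, as in the zero-freeness inductions of Dobrushin and Barvinok [16]. Its basic lemma is related to Bohr's inequality and to representations of complex weights by probability measures [17]. Deducing a gap from zero-freeness follows an idea of Penrose and Lebowitz [18].

Besides textbook facts, we use two results.

**(KP)** [19] Consider a gas of connected subsets $X$ of $\Lambda\times\mathbb Z_N$, two sets being compatible if their distance is at least $2$. There is an absolute $\delta_0>0$ with the following property. If the activities are bounded by $\delta_0^{|X|}$, then the logarithm of the partition function is an absolutely convergent sum over clusters. The absolute contributions of the clusters containing a given point sum to at most $1$.

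**(BK)** [20] If $Y_1,\dots,Y_l$ are real, centred and jointly Gaussian, the joint cumulant of $e^{\mathrm iY_1},\dots,e^{\mathrm iY_l}$ has modulus at most $\sum_{\text{trees}}\prod_{\{b,b'\}\in\text{tree}}|\mathbb EY_bY_{b'}|$.

Constants are independent of $L$ and $N$ unless stated otherwise.

## 2. The Coulomb field

Choose a real radial $g\in C_c^\infty(\mathbb R^3)$, supported in $|x|\le\frac12$, such that $f=g*g$ satisfies $\int_0^\infty f(se_1)\,ds=1$ and $f(0)=U$. This is possible because the ratio $f(0)/\int_0^\infty f(se_1)\,ds$ equals $8/3$ for the indicator of the ball. Smoothing changes the ratio arbitrarily little, and contracting $g$ increases it continuously to infinity.

Put $\dot v_r(x)=r^{-2}f(x/r)$ and $v_r=\int_1^r\dot v_\rho\,d\rho$. Then $v_\infty=v$ on $\mathbb Z^3$. Poisson summation gives, for $k\in[-\pi,\pi]^3\setminus0$,

$$0\le\partial_r\hat v_r(k)\le Cr(1+r|k|)^{-10},\qquad|k|^2(\hat v-\hat v_r)(k)=4\pi\theta(rk)+O(r^{-8}|k|^2).\tag{2.1}$$

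Here $\theta(y)=\frac1{4\pi}\int_{|y|}^\infty u\hat f(ue_1)\,du$ is a Schwartz function with $\theta(0)=1$. In particular, $|k|^2\hat v(k)=4\pi+O(|k|^2)$.

**Fields.** Imaginary time will be a circle of $N$ unit *slots* $a\in\mathbb Z_N$. Let $\mathcal C=C([0,1];\mathbb C)$. A *field* is a map $\phi:\Lambda\times\mathbb Z_N\to\mathcal C$, and $\|\phi\|$ is its supremum norm. Let $\nabla$ be the spatial lattice gradient, let $\tau_x\phi=\phi(\cdot+x,\cdot)$, and put

$$[\phi]=\sup_{x\ne y,\ a}\frac{\|\nabla\phi(x,a)-\nabla\phi(y,a)\|}{|x-y|^{1/2}} .$$

Note that $[\phi]\le2\|\nabla\phi\|$.

**Cells.** Let $J=\lfloor\log_2L\rfloor$. For $0\le j\le J$, divide $\mathbb R^3/L\mathbb Z^3$ into $\lfloor L2^{-j}\rfloor^3$ equal cubes. A *cell* $B$ of scale $j$ is such a cube together with a slot. Let $\mathcal X_B$ be the space of fields supported in that slot and within distance $2^j$ of the cube, with norm

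$$\|u\|_B=\max_{p=0,1,2}2^{j(p+1/2)}\|\nabla^pu\| .$$

At each scale these supports have bounded overlap.

**Lemma 2.** *There are independent real centred Gaussian fields $\zeta_B\in\mathcal X_B$ with $\mathbb E\exp(c_0\|\zeta_B\|_B^2)\le2$, for a fixed $c_0>0$, and with the following properties.*

1. *The sum $\zeta^{(j)}$ over the cells of scale $j$ is translation invariant. Its values are independent in different slots and at distances at least $2^{j+1}$.*
2. *The covariance of $\zeta=\sum_j\zeta^{(j)}$ is $v^\Lambda(x-x')\,\delta_{aa'}\min(\sigma,\sigma')$, where $v^\Lambda$ has Fourier coefficients $\hat v(k)$ for $k\neq0$.*

*Proof.* Let $g_{r,y}$ be the periodization of $g((\cdot-y)/r)$. Let $W_a$ be independent white noises. For $j<J$ put

$$\zeta_B(x,a)(\sigma)=\int r^{-5/2}g_{r,y}(x)\,W_a(dy\,dr\,d\sigma'),$$

integrating over $y$ in the cube, $2^j\le r<2^{j+1}$ and $0\le\sigma'\le\sigma$. For $j=J$, integrate over $r\ge2^J$ and subtract from $g_{r,y}$ its mean over $\mathbb R^3/L\mathbb Z^3$. By Poisson summation, the $p$-th derivatives of this difference are $O(L^{-p}(L/r)^{10})$.

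The identity $r^{-5}\int g(\frac{x-y}r)g(\frac{x'-y}r)\,dy=\dot v_r(x-x')$ gives properties 1 and 2.

As a function of real $x$, $\zeta_B$ has $p$-th derivatives of variance at most $C_p2^{-j(2p+1)}$. The rescaled Sobolev inequality and Doob's inequality give $\mathbb E\|\zeta_B\|_B^2\le C$. Fernique's theorem gives the exponential bound. ∎

## 3. A zero-freeness theorem

### 3.1 Statement

Let $\mathcal T=\{\phi:\|\operatorname{Im}\phi\|<b\}$. Call a function of $\phi$ *$\varrho$-local* if it depends only on the differences $\phi(y,\cdot)-\phi(0,\cdot)$ with $|y|\le\varrho$.

Let $V_*(w,\phi)\in\mathbb C$ and $P_a(w,\phi)\in(\mathcal C^3)^*$, $a\in\mathbb Z_N$, be bounded and holomorphic on $\{|w|<2\}\times\mathcal T$. We usually suppress $w$. Put $V(\phi)=\sum_xV_*(\tau_x\phi)$ and assume:

- **(V1)** $V_*=0$ at $w=0$. The coefficients of $w^p$ in $V_*$ and $P_a$ are $R_0p$-local.
- **(V2)** $DV(\phi)u=\sum_{x,a}P_a(\tau_x\phi)[\nabla u(x,a)]$.
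- **(V3)** $\|P_a\|\le\eta$ and $\|DP_a(\phi)\psi\|\le\eta\|\nabla\psi\|$.

Physically, $P$ is the polarization. Put

$$\zeta^{<i}=\sum_{j<i}\zeta^{(j)},\qquad Z^{(i)}(\phi)=\mathbb E\,e^{V(\phi+\zeta^{<i})}.$$

**Theorem 3.** *There are $b,\eta_0,C$, depending only on $R_0$ and $g$, such that the following hold for $\eta\le\eta_0$, $|w|\le1$ and $0\le i\le J+1$.*

1. *$Z^{(i)}(0)\ne0$. Every bounded holomorphic $G$ on $\mathcal T$ satisfies*
$$|\mathbb E(Ge^V)(\zeta^{<i})|\le|Z^{(i)}(0)|\,\sup_{\mathcal T}|G| .$$
2. *For all fields $\psi,u$,*
$$|D^2\log Z^{(i)}(0)(\psi,u)|\le C\eta\,\big(\|\nabla\psi\|+2^{i/2}[\psi]\big)\sum_{x,a}\|\nabla u(x,a)\| .$$
3. *For $i\le J$, with logarithms vanishing at $w=0$,*
$$|\log Z^{(i+1)}(0)-\log Z^{(i)}(0)|\le C\eta\,NL^38^{-i}.$$

The proof constrains only the Hölder seminorm of the background electric field, not its size. The polarization inherits this Hölder bound, so it couples weakly to fluctuations, whose gradients have mean zero. Rare large fluctuations are integrated out at an earlier scale, where the constraint is weak enough to admit them.

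### 3.2 A maximum principle

**Lemma 4.** *Let $Z$ be holomorphic and nonvanishing on an open subset $\mathcal U$ of a complex Banach space, with $\|DZ/Z\|\le\delta$. Let $\xi\in\mathcal U$, and let $\nu$ be a complex measure. Suppose that for $\nu$-almost every $\zeta$ the open $K$-neighbourhood of the segment $[\xi,\zeta]$ lies in $\mathcal U$, and that*

$$\int\big(e^{(\delta+2/K)\|\zeta-\xi\|}-1\big)\,d|\nu|(\zeta)\le\tfrac12 .\tag{3.1}$$

*Put $\mathcal KF=F(\xi)+\int(F(\zeta)-F(\xi))\,d\nu(\zeta)$. Then $|\mathcal KZ|\ge\frac12|Z(\xi)|$, and every bounded holomorphic $G$ on $\mathcal U$ satisfies*

$$|\mathcal K(ZG)|\le|\mathcal KZ|\,\sup_{\mathcal U}|G| .$$

*Proof.* Normalize $Z(\xi)=1$ and $\sup|G|=1$, and write $r=\|\zeta-\xi\|$. Since $|Z(\zeta)-1|\le e^{\delta r}-1$, we have $|\mathcal KZ|\ge\frac12$.

On the segment, the Schwarz–Pick lemma gives $\|DG\|\le2(1-|G|)/K$. The function $y=1-|G(\xi)|+|G-G(\xi)|$ dominates $1-|G|$, so $y'\le2y/K$ in arclength. Hence

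$$|G(\zeta)-G(\xi)|\le(1-|G(\xi)|)(e^{2r/K}-1).$$

By (3.1),

$$|\mathcal K(ZG)-G(\xi)\mathcal KZ|=\Big|\int Z(\zeta)\big(G(\zeta)-G(\xi)\big)d\nu\Big|\le\tfrac12(1-|G(\xi)|)\le(1-|G(\xi)|)\,|\mathcal KZ| .$$

The triangle inequality completes the proof. ∎

The constant in the conclusion is exactly $1$. The lemma can therefore be applied to any number of variables in succession without loss.

### 3.3 The induction

We allow each $\zeta^{(j)}$ to be multiplied by a number in $[0,1]$. This preserves the tail bound and property 1 of Lemma 2, which are all we use.

Where $Z^{(i)}\ne0$, put $P_a^{(i)}(\phi)=\mathbb E(P_ae^V)(\phi+\zeta^{<i})/Z^{(i)}(\phi)$. By (V2) and translation invariance,

$$D\log Z^{(i)}(\phi)u=\sum_{x,a}P^{(i)}_a(\tau_x\phi)[\nabla u(x,a)].\tag{3.2}$$

The coefficient of $w^p$ in $P^{(i)}_a$ is a sum of joint cumulants of coefficients of $P_a$ and of $V_*\circ\tau_x$, of total order $p$. A cumulant vanishes if its arguments split into two independent groups. Hence

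$$\text{the coefficient of $w^p$ in $P_a^{(i)}$ is $Cp2^i$-local.}\tag{3.3}$$

**Constants.** We choose, in order, a large integer $m$ with $M=2^m$, a large $K$, the width $b=CK$, and a small $\eta_0$. Constants $C$ do not depend on $m$ or $K$. Constants $C_m$ may depend on $m$.

**Domains.** The *levels* are $i=0,m,2m,\dots$. At level $i$ write $\ell=2^i$, and for a cell of scale $j\ge i$ write $k=j-i$. Put

$$r_k=K4^{k-m},\qquad\Sigma_k=2^{k^2+1},\qquad w_i=1+\ell^{-1/12}.$$

For $k\ge m\ge3$ we have $\Sigma_k/\Sigma_{k-m}\ge8^k$. Let $\mathcal U_k\subset\mathcal X_B$ be the open $K(k+1)$-neighbourhood of the set of real fields of norm at most $r_k$.

Suppose $\xi_B\in\mathcal U_k$ for all cells of scale $j\ge i$, and let $\xi^{(j)}$ be their sum at scale $j$. Since $\|\xi_B\|_B\le2K4^k$,

$$\|\nabla\xi^{(j)}\|\le CK\ell^{-2}2^{j/2},\quad\|\nabla^2\xi^{(j)}\|\le CK\ell^{-2}2^{-j/2},\quad\|\operatorname{Im}\xi^{(j)}\|\le CK(k+1)2^{-j/2}.$$

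To estimate $[\,\cdot\,]$, use the first bound for $2^j\le|x-y|$ and the second otherwise. It follows that, for an absolute $C_1$, every sum of the $\xi^{(j)}$ over distinct scales lies in the convex, translation invariant set

$$\mathcal F_i=\{\phi:[\phi]<C_1K\ell^{-2},\ \|\operatorname{Im}\phi\|<C_1K\ell^{-1/4}\}.$$

Moreover, $\psi=\sum_{j=i}^{i+k}\xi^{(j)}$ satisfies

$$\|\nabla\psi\|+\ell^{1/2}[\psi]\le CK\ell^{-3/2}\,\Theta_k,\qquad\Theta_k=\begin{cases}1,&k<m,\\2^{k/2},&k\ge m.\end{cases}\tag{3.4}$$

The first case uses $\|\xi_B\|_B\le K(k+2)$ for $k<m$. For large $m$ we have $2\mathcal F_{i+m}\subset\frac12\mathcal F_i$.

**Operators.** Let $\mu$ be the law of $\zeta_B$, and let $\mu_k$ be $\mu$ conditioned on $\|\zeta\|_B\le r_k$. Introduce one complex parameter $s_j$ for each scale. Starting from $e^{V(\phi+\sum_B\xi_B)}$, we act on each variable $\xi_B$ as follows.

- *To reach level $0$*, apply
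$$F(\xi)\mapsto F(\xi)+s_j\int_{\|\zeta\|_B>r_j}(F(\zeta)-F(\xi))\,d\mu .$$
- *From level $i$ to $i+m$, if $k\ge m$*, apply
$$F(\xi)\mapsto F(\xi)+s_j\int_{\|\zeta\|_B>r_{k-m}}(F(\zeta)-F(\xi))\,d\mu_k .$$
- *From level $i$ to $i+m$, if $k<m$*, integrate against $\mu_k$ and set $s_j=1$.

We call the first two operations *resamplings*. For $s_j=1$ they are Markov kernels, carrying $\mu_j$ to $\mu$ and $\mu_{k-m}$ to $\mu_k$ respectively. Thus all the operations on one cell compose to integration against $\mu$. Operations on different cells commute.

Let $Z_i$ be the function obtained at level $i$. It depends holomorphically on $w$, $\phi$, and the $\xi_B$ and $s_j$ of scales $j\ge i$. Let $Z_i\langle G\rangle_i$ be the result of the same operations applied to $Ge^V$. Write $\Phi=\phi+\sum_{j\ge i}\xi^{(j)}$. When all remaining $s_j$ vanish,

$$Z_i=Z^{(i)}(\Phi),\qquad\langle P_a\rangle_i=P_a^{(i)}(\Phi).\tag{3.5}$$

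**Induction hypotheses.** Let $\mathcal D_i$ be the domain

$$|w|<w_i,\qquad\phi\in\mathcal F_i,\qquad\xi_B\in\mathcal U_k,\qquad|s_j|<\Sigma_k .$$

On it, $\Phi\in2\mathcal F_i$. Put $A_0=\eta$ and $A_{i+m}=A_i(1+C_m\ell^{-1/12})$, so that $\sup_iA_i\le C_m'\eta$. We prove the following at every level.

- **(A)** On $\mathcal D_i$, $Z_i\ne0$ and $|\langle G\rangle_i|\le\sup_{\mathcal T}|G|$.
- **(B)** On $\mathcal D_i$, $\|D_{\xi_B}\log Z_i\|\le4^k/K$.
- **(C)** On $\mathcal D_i$, $\|\langle P_a\rangle_i-P^{(i)}_a(\Phi)\|\le A_iK\ell^{-3/2}$.
- **(D)** For $|w|<w_i$ and $\Phi\in2\mathcal F_i$, we have $Z^{(i)}(\Phi)\ne0$ and
$$\|DP_a^{(i)}(\Phi)\psi\|\le A_i\big(\|\nabla\psi\|+\ell^{1/2}[\psi]\big).$$

**Step 1: each operation satisfies Lemma 4 with $\delta=4^k/K$.**

For an integration, take $\xi=0$, $\nu=\mu_k$ and $\mathcal U=\mathcal U_k$. Since $\delta+2/K\le3M^2/K$, condition (3.1) holds for large $K$.

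For a resampling between levels, take $\xi\in\mathcal U_{k-m}$ and $\mathcal U=\mathcal U_k$. For the initial resampling, take $k=j$, $\xi\in\mathcal U_j$ and $\mathcal U=\{\|\operatorname{Im}\xi\|_B<K(j+2)\}$. In both cases the neighbourhood condition holds, and on the support of $\nu$,

$$\|\zeta\|_B\ge K4^kM^{-4},\qquad\|\zeta-\xi\|_B\le3M^2\|\zeta\|_B .$$

So the exponent in (3.1) is at most $9M^6K^{-2}\|\zeta\|_B^2\le\frac12c_0\|\zeta\|_B^2$. For large $K$ and every $k$,

$$\int e^{(\delta+2/K)\|\zeta-\xi\|_B}\,d|\nu|\le4\Sigma_k\exp\big(-\tfrac12c_0K^216^kM^{-8}\big)\le\tfrac12 .$$

Now apply the operations of one stage, cell by cell. If $\mathcal K$ acts on a cell other than $B$, then

$$D_{\xi_B}\log\mathcal KZ=\mathcal K(Z\,D_{\xi_B}\log Z)/\mathcal KZ .$$

By Lemma 4, the bound on this derivative is preserved. The resampling of $B$ itself multiplies the derivative by $(1-\int d\nu)\,Z/\mathcal KZ$, which has modulus at most $3$.

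Thus Lemma 4 applies to every cell in turn. One stage preserves nonvanishing and bounds on holomorphic observables, and at most triples the derivative bounds. Vector-valued observables are handled by testing against unit vectors.

**Step 2: level $0$.**

Choose $b=CK$ so that all fields that occur lie in $\mathcal T$. By (V2) and (V3),

$$\|D_{\xi_B}V\|\le C\eta\,2^{3j/2}\le4^j/(3K).$$

Step 1 gives (A) and (B). Hypothesis (C) follows from (A) and $\|P_a\|\le\eta$, and (D) follows from (V3).

From now on assume (A)–(D) at level $i$. By Step 1, (A) holds for $Z_{i+m}$, together with

$$\|D_{\xi_B}\log Z_{i+m}\|\le3\cdot4^k/K,\tag{3.6}$$

on the domain

$$\mathcal D'=\{|w|<w_i,\ \phi\in\mathcal F_i,\ \xi_B\in\mathcal U_{k-m},\ |s_j|<\Sigma_k\}\supset\mathcal D_{i+m}.$$

We keep the notation $k=j-i$ and $\ell=2^i$.

**Step 3: (C) at level $i+m$.**

Fix a point of $\mathcal D'$, with total field $\Phi$. For $k\ge m-1$, let $s^{[k]}$ be $s$ with the entries $s_j$, $j>i+k$, set to zero.

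At $s^{[k]}$, the current stage acts only on variables of scale at most $i+k$. Apply Step 1 in those variables to the observable $\langle P_a\rangle_i-P^{(i)}_a(\Phi)$, treating the second term as a constant. By (C), (D) and (3.4),

$$\big\|\langle P_a\rangle_{i+m}(s^{[k]})-P_a^{(i)}(\Phi)\big\|\le CA_iK\ell^{-3/2}\Theta_k .\tag{3.7}$$

On $\mathcal D_{i+m}$ we have $|s_{i+k}|\le8^{-k}\Sigma_k$. The Schwarz lemma in $s_{i+k}$ therefore bounds the difference of the values at $s^{[k]}$ and $s^{[k-1]}$ by $CA_iK\ell^{-3/2}2^{k/2}8^{-k}$. Summing over $k\ge m$ and using (3.5),

$$\|\langle P_a\rangle_{i+m}-P_a^{(i+m)}(\Phi)\|\le CM^{-1}A_iK(M\ell)^{-3/2}.$$

This gives (C) for large $m$.

**Step 4: (D) at level $i+m$.**

By (3.5), $Z^{(i+m)}\neq0$ on $\mathcal F_i$ for $|w|<w_i$. Put $Q=P_a^{(i+m)}-P_a^{(i)}$. By (3.7) with $k=m-1$, we have $\|Q\|\le CA_iK\ell^{-3/2}$ there. Cauchy's estimate gives, for $\Phi\in\frac12\mathcal F_i$,

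$$\|DQ(\Phi)\psi\|\le CA_i\big(\ell^{1/2}[\psi]+\ell^{-5/4}\|\psi\|\big).\tag{3.8}$$

We use locality to replace $\|\psi\|$ by $\|\nabla\psi\|$. For $\varrho\ge1$, multiply $\psi-\psi(0,\cdot)$ by a smooth cutoff that equals $1$ for $|x|\le\varrho$ and $0$ for $|x|\ge2\varrho$. If $\varrho>L/10$, use no cutoff. The result $\psi_\varrho$ satisfies

$$\|\psi_\varrho\|\le C\varrho\|\nabla\psi\|,\qquad[\psi_\varrho]\le C[\psi]+C\varrho^{-1/2}\|\nabla\psi\| .$$

Take $\varrho=\ell^{7/6}$. Then (3.8) gives

$$\|DQ(\Phi)\psi_\varrho\|\le CA_i\big(\ell^{1/2}[\psi]+\ell^{-1/12}\|\nabla\psi\|\big).$$

The coefficient $Q_p$ of $w^p$ satisfies (3.8) with an extra factor $w_i^{-p}$. By (3.3) it is $\varrho_p$-local, with $\varrho_p=CpM\ell$. Thus $DQ_p(\Phi)(\psi-\psi_\varrho)$ vanishes if $\varrho_p\le\varrho$, and otherwise equals $DQ_p(\Phi)(\psi_{\varrho_p}-\psi_\varrho)$.

For $|w|<w_{i+m}$ we have $|w|/w_i\le1-\frac14\ell^{-1/12}$. Using $[\psi]\le2\|\nabla\psi\|$,

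$$\|DQ(\Phi)(\psi-\psi_\varrho)\|\le C_mA_i\|\nabla\psi\|\sum_{p>\ell^{1/6}/(CM)}p\,\ell^{1/2}\big(1-\tfrac14\ell^{-1/12}\big)^p\le C_mA_i\ell^{-1/12}\|\nabla\psi\| .$$

Adding (D) at level $i$,

$$\|DP_a^{(i+m)}(\Phi)\psi\|\le A_i(1+C_m\ell^{-1/12})\|\nabla\psi\|+CA_i\ell^{1/2}[\psi].$$

The last constant $C$ does not depend on $m$. So (D) follows once $M^{1/2}\ge C$.

**Step 5: (B) at level $i+m$.**

First let $s=0$. Take $u\in\mathcal X_B$, where $B$ has scale $j\ge i+m$ and slot $a$, and let $x_0$ be a site in its cube. Since $\sum_x\nabla u(x,a)=0$, formula (3.2) gives

$$D\log Z^{(i+m)}(\Phi)u=\sum_x\big(P_a^{(i+m)}(\tau_x\Phi)-P_a^{(i+m)}(\tau_{x_0}\Phi)\big)[\nabla u(x,a)].$$

For $x$ in the support of $\nabla u$, the field $\psi=\tau_x\Phi-\tau_{x_0}\Phi$ has $\|\nabla\psi\|\le C2^{j/2}[\Phi]$ and $[\psi]\le2[\Phi]$. We also have

$$[\Phi]\le CK(M\ell)^{-2},\qquad\sum_x\|\nabla u(x,a)\|\le C2^{3j/2}\|u\|_B .$$

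By (D) at level $i+m$, the derivative at $s=0$ has norm at most $CA_{i+m}K4^{k-m}$. For small $\eta_0$ this is at most $\frac124^{k-m}/K$.

For general $s$ in $\mathcal D_{i+m}$, the point $\alpha s$ stays in $\mathcal D'$ for complex $|\alpha|<M^3$. By (3.6) and the Schwarz lemma, the derivatives at $s$ and at $0$ differ by at most

$$6M^{-3}4^k/K\le\tfrac124^{k-m}/K .$$

This proves (B) and closes the induction.

**Proof of Theorem 3.** Given $i$, set $\zeta^{(j)}=0$ for $j\ge i$ and use the first level that is at least $i$. Part 1 follows from (A). Part 2 follows by differentiating (3.2) and using (D).

For part 3, let $Z_\alpha$ correspond to $\zeta^{<i}+\alpha\zeta^{(i)}$, with $0\le\alpha\le1$. By (3.2), $D\log Z_\alpha(0)=0$. Gaussian integration by parts then gives

$$\partial_\alpha\log Z_\alpha(0)=\alpha\sum_{B\text{ of scale }i}\mathbb E\,D^2\log Z_\alpha(0)(\zeta_B,\zeta_B).$$

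There are at most $NL^38^{-i}$ terms, and each is $O(\eta)$ by part 2. ∎

## 4. From fermions to the potential $V$

Let $\beta$ be a large constant, to be chosen, and put $\kappa=\sqrt{\beta\lambda}$. Use a product basis of joint eigenvectors of the $h_x$ and $q_x$. Expand $\operatorname{Tr}e^{-N\beta H_L}$ in $t$ by Duhamel's formula, on a time circle of length $N$.

A *configuration* consists of $p\ge0$ insertions of operators $T_x$ at specified times, together with the basis states between them. It determines a piecewise constant charge history $q_x(\sigma)$. Put

$$\langle q,\phi\rangle=\sum_{x,a}\int_0^1q_x(a+\sigma)\,d\phi(x,a)(\sigma),$$

which is a finite sum of increments.

Let $\bar\zeta$ be the spatial mean of $\zeta$. By Lemma 2, the Coulomb weight of a configuration is $\mathbb E\,e^{\mathrm i\kappa\langle q,\zeta-\bar\zeta\rangle}$. Hence

$$\operatorname{Tr}e^{-N\beta H_L}=\mathbb E\,\Xi(\zeta-\bar\zeta),\tag{4.1}$$

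where $\Xi(\phi)$ is the expansion at $\lambda=0$ with the extra factor $e^{\mathrm i\kappa\langle q,\phi\rangle}$.

**Polymers.** Call $(x,a)$ *active* if, during slot $a$, the site $x$ is excited or lies in the cube of an insertion. The weight of a configuration factorizes over the connected components of its active set.

To check this for the fermionic sign, write each insertion in terms of products of on-site matrix units. The sign comes from regrouping these units into *excursions*. An excursion is a sequence at one site leading from its ground state back to it, or the whole sequence if the site is never in its ground state. Insertions and excursions are even, and each lies in one component. Both lists can therefore be sorted by component without changing the sign.

Thus $\Xi$ is a polymer partition function. For a configuration with active set $X$ and $p$ insertions,

$$|\langle q,\phi\rangle|\le C_2(|X|+p)\|\phi\| .$$

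Put $\vartheta=1+2C_2b\kappa$. Majorize the weight by dropping the factor $e^{\mathrm i\kappa\langle q,\phi\rangle}$, taking absolute values, setting $|t|=t_2$, and multiplying by $e^{\beta\gamma|X|+\vartheta(|X|+p)}$. We then have three estimates.

- There are at most $d_0^{|X|}$ initial states, where $d_0$ is the local dimension.
- The positions, times and matrix elements of $p$ insertions contribute at most $(C\beta t_2|X|)^p/p!$.
- Every point of $X$ not touched by an insertion contributes a factor at most $e^{-\beta\Delta}$.

Choose $t_2$ with $C\beta t_2e^\vartheta\le e^{-\beta\Delta(R+1)^3}$. The total majorized weight on $X$ is then at most

$$\big(d_0\,e^{1+\vartheta-\beta(\Delta-\gamma)}\big)^{|X|}.$$

Since $\vartheta=O(\sqrt\beta)$ uniformly in $\lambda\le\lambda_0$, we can fix $\beta$ so large that this is at most $\delta_0^{|X|}$.

By (KP), for $|t|\le t_2$ and $\|\operatorname{Im}\phi\|<2b$,

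$$\log\Xi(\phi)=\int\mathfrak m(d\Gamma)\,t^{p}e^{\mathrm i\kappa\langle q_\Gamma,\phi\rangle},\qquad\int_{\Gamma\ni(x,a)}|\mathfrak m|(d\Gamma)\,t_2^p\,e^{\beta\gamma|\Gamma|+\vartheta(|\Gamma|+p)}\le1 .\tag{4.2}$$

Here $\Gamma$ is a cluster of one-component configurations. Its size $|\Gamma|$, insertion number $p$ and charge $q_\Gamma$ are sums over its members. The measure $\mathfrak m$ is translation invariant.

**The potential.** Split $\log\Xi=V+V'$, where $V$ contains the clusters with $|\Gamma|<N$. By (4.2),

$$|V'|\le NL^3e^{-\beta\gamma N}.\tag{4.3}$$

A cluster in $V$ misses some slot. By charge conservation it is neutral at all times, and each of its sites is touched by an insertion. So $p\ge1$, and its spatial projection $\bar\Gamma$ is connected and has at most $(R+1)^3p$ sites.

Distributing each cluster equally among the sites of $\bar\Gamma$ gives $V=\sum_xV_*\circ\tau_x$.

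For $x_0\in\bar\Gamma$, neutrality lets us replace $u(x,a)$ by $u(x,a)-u(x_0,a)$ in $\langle q_\Gamma,u\rangle$. Write this difference as a sum of gradients along a shortest path, chosen covariantly under translations, and average over $x_0$. This gives covariant functionals $\pi_\Gamma(x,a)\in(\mathcal C^3)^*$, supported within distance $Cp$ of $\Gamma$, with

$$\langle q_\Gamma,u\rangle=\sum_{x,a}\pi_\Gamma(x,a)[\nabla u(x,a)],\qquad\sum_{x,a}\|\pi_\Gamma(x,a)\|\le C(|\Gamma|+p)^2.\tag{4.4}$$

Finally, insert into $V$ an auxiliary factor $z^{|\Gamma|}$, with $|z|<e^{\beta\gamma}$. The physical value is $z=1$. Put $t=t_1w$ and

$$P_a(\phi)=\mathrm i\kappa\int_{|\Gamma|<N}\mathfrak m(d\Gamma)\,z^{|\Gamma|}t^p\,e^{\mathrm i\kappa\langle q_\Gamma,\phi\rangle}\,\pi_\Gamma(0,a).$$

Then (V1) and (V2) hold, with $R_0$ depending only on $R$. Since $p\ge1$, (4.2) and (4.4) give (V3) with $\eta=C(1+\kappa)^2t_1/t_2$.

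Choose $t_1\le t_2/2$ so small that Theorem 3 applies, and set $t_0=t_1/2$. The choices are not circular, because $b$ depends only on $R$ and $g$.

## 5. Proof of Theorem 1(a) and (b)

**The gap.** Let $\mathfrak p_N(z,t)=N^{-1}\log Z^{(J+1)}(0)$. By Theorem 3 and (4.2), it is holomorphic and bounded by $CL^3$ for $|z|<e^{\beta\gamma}$ and $|t|<t_1$.

The coefficient of $z^n$ in $\log Z^{(J+1)}(0)$ is an integral of joint cumulants over tuples of clusters of total size $n$. Different slots are independent. So the cumulant vanishes unless the tuple occupies a connected set of slots.

For $n<N$ this set is a proper arc. Hence the coefficient of $z^n$ in $\mathfrak p_N$ is the same for all $N>n$. By the Schwarz lemma, $\mathfrak p_N(1,t)$ converges to a holomorphic limit $\mathfrak p(t)$, with error at most $CL^3e^{-\beta\gamma N}$.

Apply Theorem 3(1) to $G(\phi)=e^{V'(\phi-\bar\phi)}-1$, and use $V(\phi-\bar\phi)=V(\phi)$. With (4.1) and (4.3) this gives, for fixed $L$,

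$$\operatorname{Tr}e^{-N\beta H_L}=e^{N\mathfrak p}\big(1+O(Ne^{-\beta\gamma N})\big)\qquad(N\to\infty).$$

For real $t$ the trace is positive, so $e^{\mathfrak p}>0$. By continuity from $t=0$, $\mathfrak p$ is real. It follows that $\mathfrak p=-\beta E_L$ and

$$\operatorname{Tr}e^{-N\beta(H_L-E_L)}=1+O(Ne^{-\beta\gamma N}).$$

Thus the ground state is simple and the gap is at least $\gamma$. Its total charge is an integer depending continuously on $t$, so it is zero. This proves (a) and the holomorphy in (b).

**The rate.** Take $z=1$. Put $d_{L,0}=V(0)/(NL^3)$ and

$$d_{L,i}=\frac{\log Z^{(i)}(0)-\log Z^{(i-1)}(0)}{NL^3}\quad(1\le i\le J+1),$$

with $d_{L,i}=0$ for $i>J+1$. By Theorem 3(3), $|d_{L,i}|\le C8^{-i}$ for $|w|\le1$.

As in (3.3), the coefficient of $w^p$ in $d_{L,i}$ involves only tuples of clusters of spatial diameter at most $Cp2^i$. It is therefore the same for all $L>C'p2^i$. The Schwarz lemma gives, for $L'\ge L$ and $|w|\le\frac12$,

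$$\sum_i|d_{L,i}-d_{L',i}|\le C\sum_{i\ge0}8^{-i}\,2^{-cL/2^i}\le CL^{-3}.$$

Letting $N\to\infty$ yields $|E_L/L^3-E_{L'}/L'^3|\le CL^{-3}$. This proves (b). ∎

## 6. Proof of Theorem 1(c) and (d)

The claims are invariant under rescaling the energy, so we replace $H_L$ by $\beta H_L$ and take $\beta=1$.

We first identify the limits at each order in $t$. In Sections 6.1–6.3, all identities and estimates are coefficientwise in $t$, and constants may depend on the order. We write $\langle\omega\rangle^2=1+\omega^2$.

### 6.1 Bounds at fixed order

For $1\le r\le\infty$, let $e_{L,r}$ and $S_{L,r}$ be the energy per site and the response function with $v$ replaced by $v_r$. For fixed $L$, ordinary perturbation theory defines them as power series in $t$. The coefficients are smooth in $r$ and continuous at $r=\infty$.

Insert a source $\exp\sum_b\alpha_bq_{x_b}(\sigma_b)$ into the configurations of Section 4. Expand $\log\mathbb Ee^V$ in cumulants and let $N\to\infty$. At fixed order and fixed $L$, the term $V'$ contributes $O(N^Ce^{-\gamma N})$. The truncated ground-state correlations are therefore

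$$\langle q_{x_1}(\sigma_1);\dots;q_{x_n}(\sigma_n)\rangle=\int d\mathfrak M_r\prod_{b=1}^nq_{x_b}(\sigma_b),\qquad d\mathfrak M_r=\sum_{l\ge1}\frac{\varphi_r}{l!}\prod_{b=1}^lt^{p_b}\,\mathfrak m(d\Gamma_b).\tag{6.1}$$

The clusters now lie in $\Lambda\times\mathbb Z$, and $q=\sum_bq_{\Gamma_b}$. The factor $\varphi_r$ is the joint cumulant of the $e^{\mathrm i\kappa\langle q_{\Gamma_b},\zeta\rangle}$, for the Gaussian field whose spatial covariance is the periodization of $v_r$.

Let $\overline{\mathfrak M}_r$ be this measure per site and slot, and put $\mathfrak n=\sum_b(|\Gamma_b|+p_b)$. By neutrality, each covariance in (BK) can be summed by parts twice. Moreover $\sum_x|\nabla^2v_r(x)|\le C\log2r$. Summing over trees and using (4.2), we obtain at order $p$, for finite $r$ and every $s$,

$$\int\mathfrak n^s\,d|\overline{\mathfrak M}_r|\le C_s(\log2r)^{p}.\tag{6.2}$$

For $r=\infty$ the same integrals are finite at fixed $L$.

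By (6.1), $S_{L,r}=\int|\hat q(k,\omega)|^2\,d\overline{\mathfrak M}_r$, where $\hat q$ is the space-time Fourier transform. By (4.4), $|\hat q(k,\omega)|\le C\mathfrak n^2|k|/\langle\omega\rangle$. Hence

$$|S_{L,r}(k,\omega)|\le C|k|^2\langle\omega\rangle^{-2}(\log2r)^C.\tag{6.3}$$

First-order perturbation theory in $r$, together with $\langle q_x\rangle=0$, gives

$$\partial_rS_{L,r}=-\lambda(\partial_r\hat v_r)S_{L,r}^2-\frac\lambda2\int|\hat q(k,\omega)|^2\,(q,\dot v_rq)\,d\overline{\mathfrak M}_r .$$

Here $(q,\dot v_rq)=\int\sum_{x,y}q_x(\sigma)\dot v_r(x-y)q_y(\sigma)\,d\sigma$, with $\dot v_r$ periodized. The first term comes from the two pairings, and the second from the truncated four-point function.

By (2.1), the periodized $\nabla^2\dot v_r$ is $O(r^{-4})$, uniformly in $L$. Neutrality then gives $|(q,\dot v_rq)|\le C\mathfrak n^Cr^{-4}$. Therefore

$$\big|\partial_rS_{L,r}+\lambda(\partial_r\hat v_r)S_{L,r}^2\big|\le C|k|^2\langle\omega\rangle^{-2}r^{-4}(\log2r)^C.\tag{6.4}$$

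### 6.2 The polarizability

Define the power series

$$\Pi_{L,r}=\frac{S_{L,r}}{1-\lambda\hat v_rS_{L,r}},\qquad\text{so that}\qquad\partial_r\Pi_{L,r}=\frac{\partial_rS_{L,r}+\lambda(\partial_r\hat v_r)S_{L,r}^2}{(1-\lambda\hat v_rS_{L,r})^2}.$$

Since $0\le|k|^2\hat v_r\le C$, the bounds (6.3) and (6.4) give, for $r_0\le r\le\infty$,

$$|\Pi_{L,r}-\Pi_{L,r_0}|\le Cr_0^{-2}|k|^2\langle\omega\rangle^{-2},\qquad|\Pi_{L,r}|\le C|k|^2\langle\omega\rangle^{-2}.\tag{6.5}$$

Fix $r_0$. At a given order, the contributing tuples have bounded spatial diameter. So for large $L$, $\Pi_{L,r_0}$ is a function of $(k,\omega)$ that does not depend on $L$. Taylor expansion of $\hat q$ at $k=0$ gives

$$\Pi_{L,r_0}=k\cdot\chi_{r_0}(\omega)k+O_{r_0}\big(|k|^3\langle\omega\rangle^{-2}\big),$$

with $\chi_{r_0}$ symmetric. By (6.5), $\chi_{r_0}$ has a limit $\chi$ as $r_0\to\infty$, and

$$\Pi_{L,r}(k,\omega)=k\cdot\chi(\omega)k+o(1)\,|k|^2\langle\omega\rangle^{-2}\qquad(r,L\to\infty,\ k\to0),\tag{6.6}$$

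uniformly in $\omega$.

Put $\varepsilon=1+4\pi\lambda\chi$. Since $1-\lambda\hat vS_L=(1+\lambda\hat v\,\Pi_{L,\infty})^{-1}$, the limit in (c) holds coefficientwise.

### 6.3 The energy

We first justify (1.1). Let $\rho$ be a smooth cutoff, equal to $1$ near $0$ and supported in $|y|<1$. Put $F_\alpha(y)=F(\hat y)\theta(\alpha y)$. By Poisson summation, the expression in (1.1) equals

$$-\int\rho F_\alpha+\sum_{G\in2\pi\mathbb Z^3\setminus0}\widehat{(1-\rho)F_\alpha}(G).$$

The fourth derivatives of $(1-\rho)F_\alpha$ are dominated by $C(1+|y|)^{-4}$. They converge in $L^1$ to those of $(1-\rho)F(\hat y)$. So the limit exists, is independent of $\theta$, and satisfies $|\mathcal E[F]|\le C\|F\|_{C^4}$. Poisson summation applied to $\theta(\alpha\,\cdot)$ itself gives $\mathcal E[1]=-1$.

Now fix an order in $t$. For small fixed $\alpha>0$, the coefficients of $e_{L',\alpha L}$ up to that order are the same for all $L'\ge L$, by the locality argument of Section 5. The Hellmann–Feynman formula gives

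$$e_{L',\infty}-e_{L',\alpha L}=\frac1{4\pi}\int d\omega\,\frac1{L'^3}\sum_{k\ne0}\int_{\alpha L}^\infty\frac{\lambda(\partial_r\hat v_r)\,\Pi_{L',r}}{1+\lambda\hat v_r\Pi_{L',r}}\,dr .\tag{6.7}$$

By (2.1),

$$|k|^2\int_{\alpha L}^\infty\partial_r\hat v_r\,dr\le C(1+\alpha L|k|)^{-8}.$$

The normalized sum of this bound over $k\neq0$ is $O_\alpha(L^{-3})$. The part with $|k|>L^{-1/2}$ is $o(L^{-3})$. So by (6.5) and (6.6), replacing $\Pi_{L',r}$ by $k\cdot\chi k$ changes (6.7) by $o(L^{-3})$, uniformly in $L'\ge L$.

After this replacement, the $r$-integral equals

$$\sum_{l\ge1}\frac{(-1)^{l-1}}l\,(\lambda\,k\cdot\chi k)^l\,\big(\hat v^l-\hat v_{\alpha L}^l\big),$$

a finite sum at each order. By (2.1), at the cost of another $o(L^{-3})$, we may replace $|k|^{2l}(\hat v^l-\hat v_{\alpha L}^l)$ by $(4\pi)^l\theta_l(\alpha Lk)$. Here $\theta_l=1-(1-\theta)^l$ is a Schwartz function with $\theta_l(0)=1$.

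Subtract the limit $L'\to\infty$ of (6.7) from the case $L'=L$. We obtain

$$\lim_{L\to\infty}(E_L-L^3e)=\frac1{4\pi}\int d\omega\sum_{l\ge1}\frac{(-1)^{l-1}}l\Big(\sum_{n\ne0}-\int dn\Big)\big(\hat n\cdot(\varepsilon-1)\hat n\big)^l\,\theta_l(2\pi\alpha n).$$

The left side does not depend on $\alpha$. Letting $\alpha\downarrow0$ proves (1.2) coefficientwise.

### 6.4 Summing the series

We use Vitali's theorem in the following form. A bounded sequence of holomorphic functions on a disc converges if each of its Taylor coefficients converges.

Take $k=2\pi n/L$ and, for $0\le a<N$,

$$\psi(x,a)(\sigma)=e^{-\mathrm ik\cdot x}\int_a^{a+\sigma}e^{\mathrm i\omega s}\,ds .$$

Then $\|\nabla\psi\|\le C|k|/\langle\omega\rangle$ and $[\psi]\le C|k|^{3/2}/\langle\omega\rangle$. Let $\psi^*$ be the complex conjugate field. By the cumulant expansion leading to (6.1),

$$-\frac1{NL^3}D^2\log Z^{(J+1)}(0)(\psi,\psi^*)\longrightarrow\lambda S_L(k,\omega)\qquad(N\to\infty)$$

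coefficientwise. Theorem 3(2) shows that the series for $\lambda S_L$ converges on $|t|<t_0$, and that

$$|\lambda\hat v(k)S_L(k,\omega)|\le C\eta\,|n|^{1/2}\langle\omega\rangle^{-2}.\tag{6.8}$$

For real $t$ the sum of the series is the true response function, since the latter is real analytic by (a).

A symmetric matrix is determined by its quadratic form on the six vectors $e_a$ and $e_a+e_{a'}$, $a<a'$. Apply (6.8) and Vitali's theorem to these $n$, decreasing $t_1$, and hence $\eta$, if necessary. It follows that the series for $\varepsilon$ converges on the disc, with

$$\|\varepsilon(\omega)-1\|\le\tfrac12\langle\omega\rangle^{-2}.$$

Another application of (6.8) and Vitali's theorem proves the limit in (c) for every $n$.

For real $t$, the spectral representation gives $\overline{S_L(k,\omega)}=S_L(-k,\omega)$ and $\operatorname{Re}S_L\ge0$. The limit in (c) is even in $n$. Hence $\varepsilon$ is real and $\varepsilon\ge1$. This proves (c).

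The right side of (1.2) is now holomorphic on the disc, and $E_L-L^3e$ is bounded there by (b). Section 6.3 and Vitali's theorem prove (d). ∎

Finally, second-order perturbation theory gives

$$\hat n\cdot(\varepsilon(\omega)-1)\hat n=4\pi\lambda t^2\sum_\alpha\frac{|\langle\alpha|\sum_xT_x|\Omega\rangle|^2}{E_\alpha^2}\,(\hat n\cdot d_\alpha)^2\,\frac{2E_\alpha}{E_\alpha^2+\omega^2}+O\big(t^3\langle\omega\rangle^{-2}\big).$$

By the cubic symmetry of $\mathbb Z^3$, $\mathcal E[(\hat n\cdot d)^2]=-|d|^2/3$. The last fraction has integral $2\pi$ in $\omega$. Substituting into (1.2) gives (1.3).

## References

1. X. Xing, L. Lin, *Finite-size effects in periodic coupled cluster calculations*, arXiv:2302.06043.
2. X. Xing, L. Lin, *Inverse volume scaling of finite-size error in periodic coupled cluster theory*, Phys. Rev. X 14, 011059 (2024).
3. X. Xing, X. Li, L. Lin, *Unified analysis of finite-size error for periodic Hartree–Fock and second order Møller–Plesset perturbation theory*, Math. Comp. 93 (2024).
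4. H.-Z. Ye, T. C. Berkelbach, *Wavefunction-based periodic quantum chemistry*, arXiv:2607.28554.
5. C. Fefferman, *The thermodynamic limit for a crystal*, Commun. Math. Phys. 98 (1985).
6. C. Hainzl, M. Lewin, J. P. Solovej, *The thermodynamic limit of quantum Coulomb systems I, II*, arXiv:0806.1708, arXiv:0806.1709.
7. S. Chiesa, D. M. Ceperley, R. M. Martin, M. Holzmann, Phys. Rev. Lett. 97, 076404 (2006).
8. M. Holzmann, B. Bernu, D. M. Ceperley, *Finite-size analysis of the Fermi liquid properties of the homogeneous electron gas*, arXiv:1105.2964.
9. T. Kennedy, H. Tasaki, *Hidden symmetry breaking and the Haldane phase in S = 1 quantum spin chains*, Commun. Math. Phys. 147 (1992).
10. S. Michalakis, J. Zwolak, *Stability of frustration-free Hamiltonians*, Commun. Math. Phys. 322 (2013).
11. W. De Roeck, M. Salmhofer, *Persistence of exponential decay and spectral gaps for interacting fermions*, Commun. Math. Phys. 365 (2019).
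12. M. F. Lapa, M. Levin, *Stability of ground state degeneracy to long-range interactions*, arXiv:2107.11396.
13. K. Gawędzki, A. Kupiainen, *Block spin renormalization group for dipole gas and $(\nabla\phi)^4$*, Ann. Phys. 147 (1983).
14. J. Dimock, *Infinite volume limit for the dipole gas*, arXiv:0812.1765.
15. C. Fefferman, R. de la Llave, *Relativistic stability of matter I*, Rev. Mat. Iberoamericana 2 (1986).
16. A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer (2016).
17. L. L. Salcedo, *Representation of complex probabilities*, J. Math. Phys. 38 (1997).
18. O. Penrose, J. L. Lebowitz, *On the exponential decay of correlation functions*, Commun. Math. Phys. 39 (1974).
19. R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Commun. Math. Phys. 103 (1986).
20. D. Brydges, T. Kennedy, *Mayer expansions and the Hamilton–Jacobi equation*, J. Stat. Phys. 48 (1987).
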